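\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\LL}{\mathbb L}
\newcommand{\WW}{\mathbb W}
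\newcommand{\sP}{\mathsf P}
\newcommand{\dG}{\check G}
\newcommand{\dB}{\check B}
\newcommand{\dT}{\check T}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Wh}{\mathit{Wh}}
\newcommand{\Bun}{\mathit{Bun}}
\newcommand{\Loc}{\mathit{Loc}}
\newcommand{\Sh}{\mathit{Sh}}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Betti geometric Langlands with tame ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a punctured curve, the Betti geometric Langlands conjecture compares nilpotent sheaves on the moduli of bundles with unipotent level structure to ind-coherent sheaves on the moduli of local systems with invariant flags at the punctures.

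We prove this conjecture for every adjoint group and every hyperbolic punctured curve, with coefficients of characteristic zero. Reducible local systems and arbitrary local monodromies are included. We deduce it from the unramified and the local correspondences by means of two degenerations: a closed curve acquires nodes, and marked points collide.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected projective complex curve of genus $g$, and let $S\subset C$ be a nonempty finite set with $2g-2+|S|>0$. Let $G$ be a semisimple group of adjoint type, for instance $PGL(n)$, with Borel subgroup $B=TN$ and Weyl group $W$. Denote by $\Bun_G(C,S)$ the stack of $G$-bundles on $C$ with an $N$-reduction at each point of $S$. Its covectors are Higgs fields with simple poles along $S$, and the nilpotent ones form a conic Lagrangian $\cN$. The automorphic category $\Sh_\cN(\Bun_G(C,S))$ consists of sheaves microsupported in $\cN$, with coefficients in an algebraically closed field $k$ of characteristic zero.

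The dual group $\dG$ is simply connected. Denote by $\Loc_{\dG}(C,S)$ the derived stack of $\dG$-local systems on $C^\circ=C\setminus S$ with a flat $\dB$-reduction near each puncture. Ben-Zvi and Nadler \cite{BZN} conjectured that the automorphic category is equivalent to ind-coherent sheaves on this stack. The usual nilpotence condition on coherent singular support is automatic here, since a singular codirection annihilates a Borel subalgebra at each puncture.

For $S=\emptyset$ the conjecture is now a theorem \cite{GLC}. With punctures, it is known for $\mathbb P^1$ with two points, which is the local correspondence \cite{Bez,DT1,DT2}, and for $\mathbb P^1$ with three points in rank one \cite{NY3}. Tamely ramified Hecke eigensheaves have been constructed in various settings \cite{Hei,Fae,OAI}. For D-modules, a ramified Langlands functor and its local ingredients are studied in \cite{Nam}. One prediction of the Betti conjecture, invariance under deformation of the curve, is the subject of \cite{NS,FK}.

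\begin{definition}
A nilpotent sheaf is \emph{irregular} if its microsupport contains no generically regular Higgs field. The nilpotent Higgs fields which are regular everywhere, residues included, form a smooth connected open subset of $\cN$. We write $\mu$ for the microstalk along it. The \emph{Whittaker sheaf} $\Wh$ is the nilpotent sheaf corepresenting $\mu$.
\end{definition}

\begin{theorem}\label{thm:main}
There is an equivalence
\[
\Sh_\cN(\Bun_G(C,S))\simeq \IndCoh(\Loc_{\dG}(C,S)).
\]
It takes $\Wh$ to the structure sheaf, and takes the Hecke operators on $C^\circ$ and the Wakimoto operators at $S$ to tensor product with the tautological bundles. It identifies the quotient by irregular sheaves with $\QCoh(\Loc_{\dG}(C,S))$.
\end{theorem}

\begin{proof}
Acting on $\Wh$ defines a functor $\WW$ from quasi-coherent sheaves to the automorphic category. It is fully faithful by Theorem \ref{thm:ff}. Its right adjoint $\LL$ commutes with the Hecke and Wakimoto operators, and by Proposition \ref{prop:kernel} it kills exactly the irregular sheaves. By Propositions \ref{prop:compact} and \ref{prop:surj}, $\LL$ restricts to an equivalence from compact objects to coherent complexes. Both sides are compactly generated, so we conclude by ind-completion.
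\end{proof}

The main step is Theorem \ref{thm:ff}, a multiplicity one statement. We attach a second curve to $C$ along $S$ and smooth the nodes. The Whittaker sheaf of the resulting closed curve is understood by \cite{GLC}. We show that its nearby cycles are obtained from $\Wh$ by an operation \emph{local at the punctures}. We never compute this operation: its existence already makes the endomorphisms of $\Wh$ act faithfully on a known module. This argument needs generic eigenvalues at the punctures, and so sees no reducible local systems. To reach those, we regard an arbitrary local system as a generic one in which some punctures have collided.

Nadler and Shende \cite{NS} asked for the Galois counterpart of restricting automorphic sheaves to the stable Higgs bundles. The last clause of Theorem \ref{thm:main} gives such a counterpart for localization to a different open set, the generically regular Higgs bundles. We do not treat non-adjoint groups or compatibility with Eisenstein series, and we leave open:

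\begin{question}
Does Theorem \ref{thm:main} carry the automorphic gluing functor of \cite{NYglue} to its spectral counterpart?
\end{question}

\begin{remark}
Several of our tools are borrowed. Twisted nodal degenerations were brought to this subject by Nadler and Yun \cite{NYglue}. Gaitsgory and Raskin \cite{GRp} transport the Whittaker sheaf by nearby cycles along a smooth family. The projector of Section \ref{sec:nodal} is a form of Beilinson's spectral projector \cite{AGKRRV}. Proposition \ref{prop:kernel} adapts the argument of F\ae rgeman and Raskin \cite{FR}. Section \ref{sec:compact} uses the contraction method of \cite{DG,AGKRRV}, and Beraldo's idea \cite{Ber} of deducing temperedness from affineness.
\end{remark}

\section{Recollections from microlocal sheaf theory}\label{sec:micro}

Our reference is \cite{KS}. Sheaves are unbounded complexes in the analytic topology, and on stacks all conditions are imposed chart by chart. ``Constructible'' means weakly constructible: stalks may be infinite dimensional. Tensor products are derived, and a complex is \emph{discrete} if it is concentrated in degree zero. We suppress fixed cohomological shifts.

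For a complex conic Lagrangian $\Lambda$, the category $\Sh_\Lambda$ is closed under limits, colimits, Verdier duality and perverse truncation. The microstalks at smooth points of $\Lambda$ commute with these operations and are jointly conservative. Unless we say otherwise, $t$-exactness refers to the perverse $t$-structure. By Artin vanishing, $!$-pushforward along an affine map is left $t$-exact.

For a space over an interval $[0,1]$, we write $\psi$ for nearby cycles: push forward from the part over $(0,1]$ and restrict to the fiber over $0$. This commutes with proper pushforward and smooth pullback. For semialgebraically constructible sheaves, a stalk of $\psi$ is the cohomology of a compact ball in a nearby fiber. So on such sheaves $\psi$ commutes with external products, and with colimits of sheaves constructible for a fixed stratification.

Now let $Y\to D$ be a smooth family over a smooth algebraic curve, with local coordinate $t$ at a point $0\in D$. It is defined over a countable algebraically closed field $k_0\subset\mathbb C$. Choose a short ray from $0$ containing no other $k_0$-point, and identify it with $[0,1]$. Call a sheaf $F$ on $Y_1$ \emph{algebraic} if it is constructible for a stratification of $Y$ defined over $k_0$. By generic topological triviality \cite{Ver}, $F$ extends uniquely to a family $F_t$ over $(0,1]$ constructible for such a stratification. Thus $\psi F$ is defined.

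Suppose $\Lambda\subset T^*(Y/D)$ is closed, conic, defined over $k_0$, and has Lagrangian fibers. Then each $F\in\Sh_{\Lambda_1}(Y_1)$ is algebraic, $ss(F_t)\subset\Lambda_t$, and $ss(\psi F)\subset\Lambda_0$.

\begin{lemma}\label{lem:conserve}
Let $f$ be a holomorphic function on a chart whose differential meets $\Lambda_0$ in an isolated point $\xi$. The vanishing cycles of $\psi F$ along $f$ at this point are, naturally in $F$, a finite direct sum of microstalks of $F_t$ at general points of $\Lambda_t$ near $\xi$, for small $t$. The sum is nonempty if $df$ meets $\Lambda_t$ near $\xi$. In particular $\psi$ is $t$-exact on $\Sh_{\Lambda_1}$.
\end{lemma}

\begin{proof}
Intersect a small closed ball with the preimage under $f$ of a much smaller disc, so that $f$ has no $\Lambda_0$-critical points on the boundary sphere. This persists for $\Lambda_t$ and for a small generic perturbation of $f$. The vanishing cycles are the cohomology of this region relative to a boundary fiber, and may be computed on $F_t$. There they split as a sum over the Morse critical points. An isolated intersection of complex cycles survives perturbation.
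\end{proof}

\begin{lemma}[cf.\ {\cite[\S20]{AGKRRV}}]\label{lem:finite}
Let $p:Y\to Y'$ be a proper map of smooth varieties, $F$ an algebraically constructible sheaf on $Y$, and $\xi$ a covector on $Y'$. If $p^*\xi$ lies in $ss(F)$ at a finite nonempty set of points of the fiber, then $\xi\in ss(p_*F)$.
\end{lemma}

\begin{proof}
The set of $(y,\xi')$ with $p^*\xi'\in ss(F)$ has dimension at least $\dim Y'$ everywhere, and is finite over a neighborhood of $\xi$. Its image is isotropic, hence Lagrangian near $\xi$. Take $df$ transverse to the image at a general point. The vanishing cycles of $p_*F$ along $f$ are a sum of vanishing cycles of $F$ along $fp$ at isolated critical points. These are nonzero by Lemma \ref{lem:conserve} for a constant family.
\end{proof}

Nearby cycles do not commute with general colimits. We will use the following substitute.

\begin{lemma}\label{lem:colim}
Let $\Phi$ be an exact functor from algebraic sheaves on a quasi-compact open of $Y_1$ to complexes. Assume that it has finite amplitude for the ordinary $t$-structure, and commutes with filtered colimits of sheaves constructible for a fixed stratification. Then $\Phi$ commutes with every sequential colimit of algebraic sheaves whose value is algebraic.
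\end{lemma}

\begin{proof}
Taking cones and cohomology sheaves, we may assume that the $F_m$ are sheaves in degree zero and $\colim F_m=0$. We show that a class $c\in H^*\Phi(F')$, for an algebraic subsheaf $F'\subset F_m$, dies in some $H^*\Phi(F_{m'})$. We use induction on the dimension of the support of $F'$.

Let $\Omega$ be a smooth dense open in the support on which $F'$ is a local system. For a finitely generated local subsystem $L$, let $F^L\subset F'$ consist of the sections lying in $L$ over $\Omega$. The $F^L$ are constructible for a fixed stratification and exhaust $F'$, so $c$ comes from one of them. The generators of $L$ die in some $F_{m'}$. This sheaf is a local system on a dense Zariski open $\Omega'\subset\Omega$, and $\pi_1(\Omega')\to\pi_1(\Omega)$ is onto on each component. Hence the image of $F^L$ in $F_{m'}$ vanishes on $\Omega'$, and induction applies.
\end{proof}

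\section{Recollections from geometric Langlands}\label{sec:recall}

In this section and the next, $g$ is arbitrary and $S$ may be empty. Put $\Bun=\Bun_G(C,S)$ and $\cA=\Sh_\cN(\Bun)$. A sheaf is \emph{monodromic} if it is locally constant along the orbits of $T^S$, which acts on the level structure. Objects of $\cA$ are monodromic. The inclusion of $\cA$ into all sheaves has a left adjoint $\sP$. If a functor and its right adjoint both preserve nilpotence, then the functor commutes with $\sP$.

The expansion of a Higgs field at an unmarked point is the moment map for regluing by the loop group there. So covectors which match under a Hecke correspondence have the same Higgs field generically. It follows that Hecke functors preserve nilpotence and irregularity. Here and below, convolution of monodromic sheaves is a proper pushforward: the integral along $T^S$ is a tensor product over the monodromy algebra $\cO(\dT^S)$.

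On the spectral side, let $\cY$ be the stack of $\dG$-local systems on $C^\circ$, and put
\[
\cG=(\dG/\dG)^S,\qquad \cB=(\dB/\dB)^S,\qquad \cL=\Loc_{\dG}(C,S)=\cY\times_\cG\cB .
\]
We write $r:\cY\to\cG$ for restriction, and $\pi$ for both $\cB\to\cG$ and $\cL\to\cY$. As $\dG$ is simply connected, $\pi_*\cO=\cO\otimes_{\cO(\dT^S)^{W^S}}\cO(\dT^S)$ is free of rank $n=|W|^{|S|}$. For a representation $V$ of $\dG$, let $H_V$ be the Hecke functor, with values in sheaves on $\Bun\times C^\circ$. We use the same symbol for its value at a point.

\begin{theorem}\label{thm:global}
\leavevmode
\begin{enumerate}
\item \cite{NYspec} For $F\in\cA$, each $H_VF$ is locally constant along $C^\circ$. The Hecke functors define an action $\star$ of $\QCoh(\cY)$ on $\cA$.
\item \cite[\S18]{AGKRRV} If $S=\emptyset$ and all $H_VF$ are locally constant along $C$, then $F\in\cA$.
\item \cite{GLC,NT} If $S=\emptyset$, then $E\mapsto E\star\Wh$ is fully faithful on $\QCoh(\cY)$.
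\end{enumerate}
\end{theorem}

The universal monodromic affine Hecke category $\cH=\bigotimes_{s\in S}\cH_s$ acts on monodromic sheaves. Its standard and costandard objects satisfy $\Delta_y^{-1}=\nabla_{y^{-1}}$. By Artin vanishing they act left and right $t$-exactly, respectively, so tilting objects act $t$-exactly. Let $Z_V$ denote a central sheaf, and $\Xi=\boxtimes_s\,\Xi_s$ the big tilting sheaf on $(G/N)^S$. On the finite Hecke category, $\Hom(\Xi,-)$ is the microstalk at a regular covector.

\begin{theorem}[\cite{DT1,DT2,Tay}]\label{thm:local}
There is a monoidal equivalence $\cH\simeq\IndCoh(\cB\times_\cG\cB)$. It takes $Z_V$, and $\nabla_\lambda$ for dominant $\lambda$, to the bundles $V\otimes\cO$ and $\cO(\lambda)$ on the diagonal. The object $\Xi$ is self-adjoint and goes to the structure sheaf. Thus, for the resulting action of $\cH$ on $\QCoh(\cB)$,
\[
\Xi\star E=\pi^*\pi_*E,\qquad \Hom(\Xi,K)=\Gamma(\cB,K\star\cO).
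\]
Tilting objects generate $\cH$, and $\Xi\star Z_V$ is tilting.
\end{theorem}

In particular $\QCoh(\cB)$ acts on $\cA$ through the diagonal. Let $\widehat C$ be the real oriented blow-up of $C$ along $S$. The nearby cycle construction of central sheaves extends the kernel of $H_V$, acting on monodromic sheaves, to a locally acyclic family over $\widehat C$. This extension is compatible with fusion and has boundary value $Z_V$. For $F\in\cA$, the extended $H_VF$ is locally constant along $\widehat C$. Hence the commuting actions of $\QCoh(\cY)$ and $\QCoh(\cB)$ agree on $\QCoh(\cG)$; see \cite[\S6.3]{NYspec} and \cite{Tay}. Acting on $\Wh$ therefore defines
\[
\WW:\QCoh(\cL)=\QCoh(\cY)\otimes_{\QCoh(\cG)}\QCoh(\cB)\longrightarrow\cA .
\]
Since $\Wh$ is compact, the right adjoint $\LL$ is continuous and commutes with both actions.

Let $\cY^\fr=\Spec R$ classify local systems framed at a base point. Write $E^\fr$ for the $R$-module underlying $E\in\QCoh(\cY)$, and $\mathcal R\in\QCoh(\cY)$ for the pushforward of the structure sheaf of $\cY^\fr$. Put
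\[
\mu^\fr(F)=\mu(\mathcal R\star F)=(\pi_*\LL F)^\fr,\qquad A=\mu^\fr(\Wh).
\]
Then $A$ is the dg $R$-algebra of $\mathcal R$-linear endomorphisms of $\mathcal R\star\Wh$. Each $\mu^\fr(F)$ is an $A$-module, and $\mu^\fr(E\star F)=E^\fr\otimes_R\mu^\fr(F)$. When $S=\emptyset$, Theorem \ref{thm:global}(3) says that $A=R$. For a field-valued point $\sigma$ of $\cY^\fr$, let $k_\sigma\in\QCoh(\cY)$ be the pushforward of its field. The fiber of $A$ at $\sigma$ is $A_\sigma=\mu(k_\sigma\star\Wh)$.

\section{Whittaker sheaves}\label{sec:whit}

Having no exponential sheaf, we use the Kirillov form of the Whittaker model of \cite{FGV}. A \emph{Pl\"ucker datum} on a bundle $\mathcal P$ is a system of nonzero rational maps $\omega^{\langle\lambda,\rho\rangle}\to V^\lambda_{\mathcal P}$, indexed by the dominant weights of $G$ and satisfying the Pl\"ucker relations. Let $p:Z\to\Bun$ classify Pl\"ucker data regular on $C^\circ$, modulo scaling by $T$. This map is ind-proper.

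At a point of $C^\circ$ where the datum has no zero, one can reglue by the $\omega^\rho$-twisted loop group of $N$. Residues along the simple roots map this group onto $\mathbb G_a^\ell$, where $\ell$ is the rank. Call a monodromic sheaf on $Z$ \emph{quasi-Whittaker} if it is equivariant for the kernel. Call it \emph{Whittaker} if, in addition, its $!$-average along each factor $\mathbb G_a$ vanishes. Hecke functors commute with regluing and $!$-averaging, so they preserve both conditions. Let $\cW$ be the colimit, over the order of the poles, of the categories of Whittaker sheaves.

Fixing the zeros and poles of the datum, and its relative positions with the flags at $S$, defines a stratum of $Z$. Its quotient by the kernel above is $(\mathbb A^I\times T^S)/T$, up to unipotent stabilizers, so quasi-Whittaker sheaves are pulled back from there. Here $I$ is the set of simple roots whose residue is a well defined function on the stratum. The torus acts on $\mathbb A^I$ by these roots, and on each factor of $T^S$ through an element of $W$.

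Whittaker sheaves vanish on a stratum unless it is \emph{relevant}, meaning that $I$ contains all simple roots. For a conic sheaf on $\mathbb A^1$, compactly supported cohomology is the costalk at the origin. So on a relevant stratum the Whittaker sheaves are the $*$-extensions of local systems on $(\mathbb G_m^\ell\times T^S)/T\simeq T^S$.

Define a $W^S$-invariant function on $\dT^S$, and hence a function on $\cG$, by
\[
\delta(\chi)=\prod_{(\gamma_s)}\Big(\prod_{s\in S}\gamma_s(\chi_s)-1\Big).
\]
The product runs over the tuples whose entries all lie in the Weyl orbit of a single fundamental coweight of $G$. The function $\delta$ acts on monodromic sheaves by monodromy.

\begin{lemma}\label{lem:generic}
If $F$ is quasi-Whittaker with bounded poles, then $F[\delta^{-1}]$ is Whittaker.
\end{lemma}

\begin{proof}
If $i\notin I$, the $i$-th fundamental coweight acts only on $T^S$. The monodromy along it is then trivial, so $\delta$ kills the stalks on this stratum. On a relevant stratum, the same applies to the $!$-restriction to the $i$-th coordinate hyperplane.
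\end{proof}

The relevant strata have no zeros on $C^\circ$. They are indexed by the elements $v$ of the extended affine Weyl group of $G^S$ which are minimal in $vW^S$, and their closure order is compatible with length. The stratum $v=1$ has $T$-bundle $\omega(S)^\rho$ and flags in general position. Its closure contains no other relevant stratum. Let $w_v\in\cW$ be the extension by zero of the object given by the universal local system on $T^S$, and put $w=w_1$. The $w_v$ are compact generators of $\cW$.

\begin{proposition}\label{prop:AB}
The functor $E\mapsto E\star w$ is an equivalence $\QCoh(\cB)\simeq\cW$. It commutes with the action of each $K\in\cH$.
\end{proposition}

\begin{proof}
We use the $\mathbb P^1$-fibrations attached to simple reflections, as in \cite{AB}. If $v<v'$ are relevant and differ by a simple reflection, the larger stratum is a line bundle over the smaller, and the corresponding standard object takes $w_v$ to $w_{v'}$. For $u\in W^S$, the only relevant stratum which $\Delta_u\star w$ can meet is $v=1$. Thus $\Delta_v\star w=w_v$, and $\Delta_{vu}\star w$ is extended by zero from the stratum $v$. Since the objects $\cO(\lambda)\star\Delta_u$ generate $\cH$, the objects $\cO(\lambda)\star w$ generate $\cW$.

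For $y\notin W^S$ we obtain $\Hom(w,\nabla_y\star w)=\Hom(\Delta_{y^{-1}}\star w,w)=0$. So $\Hom(w,K\star w)$ depends only on the $!$-restriction of $K$ to $(G/N)^S$. On the stratum $v=1$, the functor $\Hom(w,-)$ is vanishing cycles at a covector with regular nilpotent residues. A regular nilpotent lies in only one Borel subalgebra. So near this covector, a kernel on $(G/N)^S$ acts by tensor product over $\cO(\dT^S)$ with its regular microstalk. We get a natural isomorphism
\[
\Hom(w,K\star w)\simeq\Hom(\Xi,K)=\Gamma(\cB,K\star\cO),
\]
taking the identity to $1$. Taking $K$ in $\QCoh(\cB)$ gives full faithfulness. Applying the formula to $E'\star K\star E$, for all perfect $E'$, gives the last claim.
\end{proof}

The sheaf $p_!w$ corepresents the usual Whittaker functional. By \cite{NT}, including the tame case treated there, this functional is $\mu$ on $\cA$. That is, $\Wh=\sP p_!w$. Applying $\sP p_!$ to Proposition \ref{prop:AB} gives, for $K\in\cH$ and $E\in\QCoh(\cB)$,
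\begin{equation}\label{eq:xi}
K\star\Wh\simeq(K\star\cO)\star\Wh,\qquad \Xi\star E\star\Wh\simeq r^*\pi_*E\star\Wh,\qquad \mu(\Xi\star-)\simeq\mu^{\oplus n}.
\end{equation}
There are analogous formulas for a single $\Xi_s$. If $S\neq\emptyset$, then $\mu^{\oplus n}H_V\simeq\mu(\Xi\star Z_V\star-)$ is $t$-exact. So $\mu^\fr$ is $t$-exact, and $E\star\Wh$ is connective for connective $E\in\QCoh(\cY)$.

Next we add a marked point $x$. A superscript $+$ refers to $S\cup\{x\}$. Let $\varpi:\Bun^+\to\Bun$ be the projection, and let $\cO_\cY\in\QCoh(\cY^+)$ be the structure sheaf of the derived locus of trivial monodromy at $x$.

\begin{lemma}\label{lem:forget}
The sheaf $\varpi^*\Wh$ lies in the subcategory generated by $\cH_x\star\Wh^+$. There is a compact $K_0\in\cH_x$ such that
\[
K_0\star\varpi^*\Wh\simeq\cO_\cY\star\Wh^+,\qquad \mu^+(K_0\star\varpi^*-)\simeq\mu^{\oplus|W|}.
\]
Consequently $H^0(A_{\sigma_0})$ has dimension $n$ at the trivial local system $\sigma_0$.
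\end{lemma}

\begin{proof}
The functor $\sP$ commutes with $\varpi^*$, so we may work with $\varpi^*w\in\cW^+$. It lives on strata whose indices at $S$ are trivial, which gives the first claim. Let $v$ be one of these strata. Then $\varpi_!w^+_v=w$. Put $K_0=\Xi_x\star\Delta_v^{-1}$. The formula for $\mu^+$ follows by adjunction.

By Proposition \ref{prop:AB}, $K_0\star\varpi^*w=E\star w^+$, where $E$ is the pushforward to $\cB\times\dG/\dG$ of the object corresponding to $\Delta_v^{-1}\star\varpi^*w$. For $E'\in\QCoh(\cB)$ and a representation $V$,
\[
\Gamma(E\otimes(E'\boxtimes V))=\Hom(H_{V^*}w,E'\star w)=\Gamma(E')\otimes V^{\dG}.
\]
The last equality is the Casselman--Shalika formula \cite{FGV}: for nontrivial irreducible $V$, the sheaf $H_Vw$ vanishes where there is no pole at $x$. So $E$ pushes forward to the structure sheaf of $\cB\times B\dG$. The monodromy around $x$ acts trivially, so $E$ is the structure sheaf of the identity section. This proves the remaining formula.

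It follows that $A^+\otimes_{R^+}R\simeq A^{\oplus|W|}$. Now remove the marked points one at a time and apply Theorem \ref{thm:global}(3).
\end{proof}

From now on $S$ is nonempty and $2g-2+|S|>0$.

\begin{proposition}\label{prop:kernel}
An object $F\in\cA$ is irregular if and only if $\LL F=0$. In that case $\Xi_s\star F=0$ for each $s\in S$.
\end{proposition}

\begin{proof}
By \eqref{eq:xi}, $\LL F=0$ if and only if $\mu$ kills every Hecke transform of $F$, at marked and unmarked points. This holds for irregular $F$.

Conversely, suppose $ss(F)$ contains a generically regular Higgs field, and fix an everywhere regular $\xi\in\cN$. As $G$ is adjoint, the two are isomorphic away from a finite set $S'\supset S$. Consider the modifications of the bundle underlying $\xi$ along $S'$. They form a product of affine flag varieties (at $S$) and affine Grassmannians. Those which carry $\xi$ into $ss(F)$ form a nonempty closed subset $\Sigma$.

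Choose a minimal Schubert variety $\overline O$ meeting $\Sigma$. Then $\Sigma\cap\overline O$ is projective and lies in the open orbit $O$. The flag factors of $O$ are affine spaces. Each Grassmannian factor is an affine bundle over a partial flag variety, and $\Sigma$ lies over the unique parabolic containing the value of $\xi$. So $\Sigma\cap\overline O$ is also affine, and hence finite.

Now convolve $F$ with the product of the standard and Satake kernels attached to $O$. The pullback of $\xi$ lies in the microsupport of the integrand exactly along $\Sigma\cap\overline O$. Embedding $\overline O$ equivariantly in a projective space, we may apply Lemma \ref{lem:finite}. Thus $\mu$ of the convolution is nonzero.

Finally let $F$ be irregular, and let $F'$ be its $!$-restriction to a fiber $G/N$ of the map forgetting the level structure at $s$. Covectors in $ss(F')$ are limits of residues of covectors in $ss(F)$, so they are irregular nilpotents. This is a closed $G$-invariant condition, so it persists after averaging $F'$ along the universal cover of $B$. The average lies in the finite Hecke category and has zero regular microstalk. Hence $\Hom(\Xi_s,F')=0$. These complexes are the costalks of $\Xi_s\star F$.
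\end{proof}

\begin{corollary}\label{cor:perverse}
Let $E\in\QCoh(\cY)$. If $E^\fr\otimes_RA$ is discrete, then $E\star\Wh$ is perverse. In particular $k_\sigma\star\Wh$ is perverse whenever $A_\sigma$ is discrete.
\end{corollary}

\begin{proof}
Let $F$ be a perverse cohomology sheaf of $E\star\Wh$ in a nonzero degree. Since $\mu^\fr$ and $\Xi$ are $t$-exact, we have $\mu^\fr(F)=0$ and $\Xi\star F\simeq F^{\oplus n}$. By \eqref{eq:xi} and adjunction, the first equation gives $\LL(\Xi\star F)=0$. So $F$ is irregular, and then $F^{\oplus n}\simeq\Xi\star F=0$.
\end{proof}

\section{Degeneration to a nodal curve}\label{sec:nodal}

Attach a smooth curve $C'$ of genus two to $C$ along $S$. Let $\cC\to D$ be a smoothing with twisted nodes $\{zz'=t\}/\mu_m$, where $\mu_m$ acts with weights $(1,-1)$ and $z$ is the coordinate on $C$. We take $m$ larger than twice the Coxeter number. Let $\mathfrak B\to D$ be the smooth stack of $G$-bundles on the fibers for which $\mu_m$ acts through $\rho$ at each node. As in \cite{NYglue},
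\[
\mathfrak B_0=(\Bun_G(C,S)\times\Bun_G(C',S))/T^S .
\]
Choose a ray as in Section \ref{sec:micro}. A subscript $1$ refers to the closed curve $C_1$ at its end, with no marked points. A copy of $C^\circ$ sits in $C_1$, giving a restriction map $\cY_1\to\cY$.

The Whittaker microstalk for $C'$ is given by pairing with a compactly supported semialgebraically constructible sheaf on a chart. For a sheaf on $\mathfrak B_0$, pull back to the product, take this pairing in the second factor, and convolve with the universal local system on $T^S$. This defines a functor $\Pi$ to monodromic sheaves on $\Bun$. Put $\Psi=\Pi\psi$.

\begin{lemma}\label{lem:Psi}
The functor $\Psi$ takes $\cA_1$ to $\cA$, and there it is continuous and $\QCoh(\cY)$-linear. Moreover $\mu\Psi\simeq\mu_1^{\oplus e}$ for some $e>0$.
\end{lemma}

\begin{proof}
The special fiber of the relative nilpotent cone is the product of the cones for $C$ and $C'$, modulo $T^S$. So $\Psi$ preserves nilpotence. It is continuous because nilpotent sheaves are constructible for a fixed stratification. Hecke functors away from the nodes are proper with locally acyclic kernels, so they commute with $\psi$.

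Now $\mu\Psi F$ is the microstalk of $\psi F$ at a point $\xi$ which is everywhere regular on both components. We apply Lemma \ref{lem:conserve}. Since the coarse curves are stable, the Hitchin bases form a vector bundle over $D$ of rank $\dim\mathfrak B_t$. So on a chart of relative dimension $d$, the relative nilpotent cone is cut out by $d$ equations. It therefore meets the graph of $df$ in at least a curve, which is not contained in $t=0$. Thus the sum in Lemma \ref{lem:conserve} is nonempty.

It remains to see that Higgs fields on $C_t$ near $\xi$ are everywhere regular. Away from the nodes this is an open condition. Near a node, the component of $\rho$-degree $j$ involves only monomials $z^az'^b$ with $a-b\equiv j \pmod m$. Conjugation by $z^{-\rho}$ multiplies it by $z^{-j}$. Where $|z'|\le|z|\ll1$, the result is close to the residue of $\xi|_C$, hence regular. The other half of the neck is symmetric.
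\end{proof}

To study $\Psi(\Wh_1)$ we need a formula for $\sP$ on $C_1$. Let $Y\to C_1$ be a local homeomorphism from a contractible surface, with dualizing complex $\omega_Y$, and let $y\in Y$. Put
\[
h_Y(V)F=\Gamma_c(Y,H_VF\otimes\omega_Y),\qquad h_y(V)F=(H_VF)_y .
\]
By fusion, all such functors commute. There is a natural map $a:h_y(V)\to h_Y(V)$. The diagonal of $Y$ gives maps $h_Y(V\otimes V')\to h_Y(V)h_Y(V')$. These are coassociative and compatible with $a$, with counit $h_Y(k)=\id$. Define $\Theta_{Y,V}$ as the pushout of
\begin{equation}\label{eq:pushout}
\id=h_Y(k)\xleftarrow{\ \mathrm{ev}\ }h_Y(V\otimes V^*)\longrightarrow h_Y(V)h_Y(V^*),
\end{equation}
and let $\eta:\id\to\Theta_{Y,V}$ be the structure map.

\begin{lemma}\label{lem:theta}
There is a map $b:h_Y(V)\to\Theta_{Y,V}h_y(V)$ with $ba=\eta$ and $\Theta_{Y,V}(a)\,b=\eta$. Hence iterating $\eta$ inverts $a$. Conversely, an exact functor which inverts $a$ for $V$, $V^*$ and $V\otimes V^*$ inverts $\eta$.
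\end{lemma}

\begin{proof}
Using the coevaluation at $y$, define $b$ as the composite
\[
h_Y(V)\to h_Y(V)h_y(V^*)h_y(V)\to h_Y(V)h_Y(V^*)h_y(V)\to\Theta_{Y,V}h_y(V).
\]
The zigzag identity for $V$ gives $ba=\eta$. By coassociativity, $\Theta_{Y,V}(a)\,b$ factors as
\[
h_Y(V)\to h_Y(V\otimes V^*\otimes V)\to h_Y(V\otimes V^*)h_Y(V)\to\Theta_{Y,V}h_Y(V).
\]
By \eqref{eq:pushout} the last arrow factors through evaluation, and the zigzag identity again gives $\eta$. For the converse, comparison with $h_y$ shows that the right arrow of \eqref{eq:pushout} is inverted.
\end{proof}

Fix a faithful self-dual $V$, and put $\Theta=\Theta_{\widetilde C_1,V}$ for the universal cover $\widetilde C_1$. We claim that
\begin{equation}\label{eq:projector}
\sP F=\colim_j\Theta^jF .
\end{equation}
Indeed, on the colimit $a$ is an isomorphism for every $y$. So $H_V$ of the colimit is locally constant along $C_1$. By fusion the same holds for all representations, and the colimit is nilpotent by Theorem \ref{thm:global}(2). On the other hand $\sP$ inverts $a$, and hence $\eta$.

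\begin{proposition}\label{prop:key}
There is an $E\in\QCoh(\cB)$ with $\Psi(\Wh_1)[\delta^{-1}]\simeq E\star\Wh$.
\end{proposition}

\begin{proof}
Introduce a second parameter $\epsilon$, with $0<t\ll\epsilon\ll1$. Cover $C_t$ by an \emph{outer} region, on the $C$ side of the circles $|z|=\epsilon$, and an \emph{inner} region, on the $C'$ side of the circles $|z|=2\epsilon$. Let $Y$ be the universal cover of the inner region, and put $\Theta'=\Theta_{Y,V}\Theta_{Y,V\otimes V}$. For a semialgebraically constructible family $F$ of sheaves on $\mathfrak B_t$, depending on $(t,\epsilon)$, put
\[
\phi(F)=\psi_\epsilon\,\Pi\,\psi_t(F),\qquad \Phi(F)=\colim_j\ \sP\phi(\Theta'^jF).
\]

\emph{Step 1: $\Phi$ inverts $\id\to\Theta$.} We treat the representations $V$ and $V\otimes V$ together. By Lemma \ref{lem:theta}, $\Phi$ inverts $a$ for the universal cover of the inner region.

Let $Y'$ be the universal cover of the outer region, or of one of the annuli where the regions overlap. Hecke functors there commute with $\Pi\psi_t$. After $\Pi$ the sheaves are monodromic, so the Hecke kernel extends over $\widehat C$. By properness and the K\"unneth formula, $\phi(h_{Y'}(V)F)$ is the integral over $\widehat C$ of $H_V\phi(F)$ against the limit, as $\epsilon\to0$, of the $!$-pushforward of $\omega_{Y'}$. The functor $\sP$ commutes with $H_V$ at every point of $\widehat C$, hence with this integral. But $H_V\sP\phi(F)$ is locally constant along $\widehat C$, so its integral is the homology of $Y'$ with these local coefficients. Since $Y'$ is contractible, $\sP\phi$ inverts $a$ for $Y'$, and so does $\Phi$.

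Now $\widetilde C_1$ is a tree of copies of these universal covers. Mayer--Vietoris expresses $h_{\widetilde C_1}(V)F$ as the cone of a map from a sum over edges to a sum over vertices. The summands fall into finitely many isomorphism classes, so $\Phi$ commutes with the sums. After applying $\Phi$, we have the homology of a tree with locally constant coefficients. Hence $\Phi$ inverts $a$ for $\widetilde C_1$, and Lemma \ref{lem:theta} completes the step.

\emph{Step 2: $\Psi(\Wh_1)=\Phi(F_0)$, where $F_0$ is the sheaf $p_!w$ for $C_1$.} The Hecke transforms of $\Wh_1$ are locally constant along the curve. So $\Theta'\Wh_1=\Wh_1$ and $\Phi(\Wh_1)=\Psi(\Wh_1)$. By \eqref{eq:projector}, $\Wh_1=\colim_i\Theta^iF_0$. Each term is algebraic, because $\Theta$ is built from integrals against local systems over all of $C_1$. Lemma \ref{lem:colim} applies to each stalk of $\phi\Theta'^j$. Therefore $\Phi(\Wh_1)=\colim_i\Phi(\Theta^iF_0)$, which is $\Phi(F_0)$ by Step 1.

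\emph{Step 3: the sequence $\phi(\Theta'^jF_0)$ lifts to quasi-Whittaker sheaves on $Z$.} Choose a relative divisor $\mathcal D\subset\cC$ disjoint from $C'$, and a function $f$ with poles along $\mathcal D$ which is nonconstant on $C$. Let $\mathfrak Z_d$ classify a point of $\mathfrak B$, legs $x_1,\dots,x_d$ on the coarse curve away from $\mathcal D$, and a Pl\"ucker datum modulo $T$ on the complement of $C'$ and the legs.

We claim that $\mathfrak Z_d$ is ind-proper over the bundle and the legs. Multiplication by a power of $\prod(f-f(x_i))$ turns the Pl\"ucker maps into sections of fixed vector bundles twisted by $\alpha\mathcal D+\beta C'$. The line bundle $\cO(C')$ is negative on $C'$. So over a quasi-compact open of $\mathfrak B$, and for $\beta\gg\alpha$, a nonzero section on the special fiber is nonzero on $C$. Thus bounding the poles defines closed substacks of finite type. The curve $\cC\setminus C'$ is smooth over $D$ with irreducible fibers. Over a discrete valuation ring, apply the Iwasawa decomposition at the generic point of its special fiber. This gives a rescaling by $T$, unique up to units, for which a given datum extends. This proves the claim.

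The diagram \eqref{eq:pushout} is the pushforward of a diagram of sheaves with two legs. The map $\eta$ comes from placing both legs at a point $y$, which we take on a section through a smooth point of $C'$. The same formulas apply to sheaves on the $\mathfrak Z_d$. Starting from $w$, they lift the sequence $\Theta'^jF_0$ to a sequence of sheaves on $\mathfrak Z_{4j}$. These have the quasi-Whittaker equivariance at all points away from the legs.

Apply $\phi$ upstairs. By properness and base change, this commutes with pushforward. The equivariance is expressed by smooth pullbacks, so it is preserved at every point of $C^\circ$. The poles are bounded for each $j$, because the bound above depends only on the bundle on $C'$, which $\Pi$ confines to a compact set. After $\epsilon\to0$ all legs lie on $C'$, so the Pl\"ucker datum is regular on $C^\circ$. Integrating out the legs gives the required sequence on $Z$.

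By Lemma \ref{lem:generic}, this sequence lies in $\cW$ once $\delta$ is inverted. By Proposition \ref{prop:AB} its colimit is then $E\star w$ for some $E$. Apply $\sP p_!$ and Step 2.
\end{proof}

\begin{lemma}\label{lem:rep}
\leavevmode
\begin{enumerate}
\item The map $\cY_1^\fr\to\cY^\fr$ is faithfully flat with geometrically irreducible fibers, and is smooth at some point over $\sigma_0$. The ring $R_1$ is a domain.
\item For any $h\in\dG$, the map $\dG^2\to(\dT/W)^3$ taking $(a,b)$ to the classes of $a$, $b$ and $abh$ is dominant. The map $\cY^\fr\to(\dT/W)^S$ is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map factors through $\cY^\fr\times\dG^{|S|-1}$, over which it is a base change of $[a_1,b_1][a_2,b_2]:\dG^4\to\dG$. By Frobenius' formula, the fiber of the latter over $h\in\dG(\mathbb F_q)$ has $|\dG(\mathbb F_q)|^3\sum_\chi\chi(h)\chi(1)^{-3}$ points. The sum tends to $1$, because $\sum_\chi\chi(1)^{-2}\to1$ as $q\to\infty$ \cite{LS}. By Lang--Weil, every fiber has the expected dimension and is geometrically irreducible. This gives flatness. The point $(a,b,b,a)$ is a smooth point over $h=1$ if $a,b$ generate a dense subgroup. An irreducible complete intersection with a smooth point is integral.

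(2) For general $(a,b)$ the three elements are regular semisimple. A linear relation among the differentials would give a nonzero element of $\check{\mathfrak g}$ fixed by both $a$ and $b$. The second claim follows from the first when $g=0$, and from dominance of the commutator map when $g>0$.
\end{proof}

\begin{corollary}\label{cor:M}
There is a nonzero finite free $R_1$-module $M$ with an action of $A\otimes_RR_1$. Every fiber $A_\sigma$ is nonzero. If $\delta(\sigma)\ne0$, then $A_\sigma$ is discrete and acts faithfully on $M_\sigma$.
\end{corollary}

\begin{proof}
Put $M=\mu^\fr(\Xi\star\Psi\Wh_1)$. By \eqref{eq:xi}, Lemma \ref{lem:Psi} and Theorem \ref{thm:global}(3), it is $R_1^{\oplus ne}$. By Lemma \ref{lem:rep}, each $M_\sigma$ is nonzero and discrete. By Proposition \ref{prop:key} and \eqref{eq:xi}, we have $M[\delta^{-1}]\simeq(r^*\pi_*E)^\fr\otimes_RA$ as $A$-modules. So for $\delta(\sigma)\neq0$, the module $M_\sigma$ is a nonempty sum of shifts of $A_\sigma$.
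\end{proof}

\section{Collision of marked points}\label{sec:collision}

Fix $s\in S$ and add a marked point $x$ near $s$. Restriction to the complement of a disc containing both points gives a map $\cY^+\to\cY$. Together with the monodromy at $x$, it identifies $\cY^{+,\fr}=\cY^\fr\times\dG$.

\begin{lemma}\label{lem:collide}
There is a continuous, $t$-exact, $\QCoh(\cY)$-linear functor $\Psi':\cA^+\to\cA$ with $\Psi'\varpi^*\simeq\id$. For compact $K\in\cH_x$, the functor $\Psi'(K\star\varpi^*-)$ is convolution with an object of $\cH_s$. This object is unchanged when further points are marked away from $s$.
\end{lemma}

\begin{proof}
Let $x$ have local coordinate $t^m$, with $m$ large. Trivialize a bundle near $s$ compatibly with its $N$-reduction, and write the reduction at $x$ as $t^{-\rho}b$ with $b\in G/N$. A change of trivialization $\gamma(z)$ has $\gamma(0)\in N$. It acts on $b$ by $t^\rho\gamma(t^m)t^{-\rho}$, which tends to $1$ as $t\to0$. So the stacks $\Bun^+$ fit into a smooth family with special fiber $\Bun\times G/N$.

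Define $\Psi'$ as nearby cycles followed by restriction to a very general $b$. The limit of the nilpotent cones is a conic Lagrangian. Its Higgs fields are nilpotent, by continuity of the moment map at an unmarked point. A very general slice is noncharacteristic for it. Hence $\Psi'$ preserves nilpotence, and it is $t$-exact by Lemma \ref{lem:conserve}. Continuity and linearity hold as in Lemma \ref{lem:Psi}, and $\Psi'\varpi^*\simeq\id$ because $\varpi^*F$ is a constant family.

Finally, $K\star\varpi^*F$ is the convolution of $F$ with a monodromic kernel. This kernel lives on the product of $G/N$ with the family degenerating the affine Grassmannian at $x$ to the enhanced affine flag variety at $s$. By properness and the K\"unneth formula, we may take nearby cycles of the kernel and restrict it to $b$. This does not involve the other marked points, as one ray and one $b$ serve for countably many choices of them.
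\end{proof}

\begin{proposition}\label{prop:flat}
The algebra $A$ is discrete and faithfully flat over $R$.
\end{proposition}

\begin{proof}
Call $\sigma$ \emph{good} if $A_\sigma$ is discrete. Since $R$ is regular and no fiber vanishes, it suffices to show that every field-valued point is good. By Corollary \ref{cor:M}, points with $\delta\neq0$ are good, for every marked curve.

Add two marked points near $s$, with generic monodromies, keeping $\sigma$ fixed outside a disc. By Lemma \ref{lem:rep}(2) the result has $\delta\neq0$. So it is enough to add one point, and to prove that $\sigma$ is good if the generic point of $\{\sigma\}\times\dG\subset\cY^{+,\fr}$ is good.

Let $O$ be the ring of functions on $\{\sigma\}\times\dG$. For a tilting object $K\in\cH_x$, put
\[
M_K=\mu\big(\Xi_s\star\Psi'(K\star k_\sigma\star\Wh^+)\big).
\]
This is a connective module over $A_\sigma\otimes O$. By Corollary \ref{cor:perverse}, its fiber at any good point of $\Spec O$ is discrete. By Lemmas \ref{lem:forget} and \ref{lem:collide} and by \eqref{eq:xi}, its fiber at $1\in\dG$ is the $A_\sigma$-module $A_\sigma\otimes E_K$. Here $E_K$ is a complex of vector spaces which depends only on $K$ and on the monodromy of $\sigma$ at $s$.

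We claim that each $E_K$ is discrete and that some $E_K$ is nonzero. To check this, we may first mark three more points away from $s$, with generic monodromies whose product is $1$. So we may assume $\delta(\sigma)\neq0$. Then $(\sigma,1)$ is good, and $E_K$ is discrete. Suppose that all $E_K$ vanish. Since tilting objects generate $\cH_x$, Lemma \ref{lem:forget} shows that $\mu\Psi'$ kills $k_{(\sigma,1)}\star\varpi^*\Wh$. This object is a sum of shifts of $\varpi^*(k_\sigma\star\Wh)$, on which $\mu\Psi'$ takes the nonzero value $A_\sigma$. This contradiction proves the claim.

Return to the original $\sigma$, and choose $K$ with $E_K\neq0$. By connectivity, a basis of $E_K$ lifts to $H^0(M_K)$. We get a map
\[
A_\sigma\otimes O\otimes E_K\longrightarrow M_K
\]
which is an isomorphism at $1\in\dG$, hence on each infinitesimal neighborhood of $1$. The cohomology of the source is free over $O$, so the map is injective on cohomology. It remains so at the generic point, where the target is discrete. Thus $A_\sigma$ is discrete.
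\end{proof}

\begin{theorem}\label{thm:ff}
The functor $\WW:\QCoh(\cL)\to\cA$ is fully faithful.
\end{theorem}

\begin{proof}
Put $\bar R=(\pi_*\cO_\cL)^\fr$, an algebra which is free over $R$ with some basis $b_1,\dots,b_n$. We first show that the unit map $\bar R\to A$ is an isomorphism.

Compute $\mu^\fr(\Xi\star\Wh)$ in two ways using \eqref{eq:xi}, keeping track of the action of $\cO(\dT^S)$ on $\Wh$. This gives $A^{\oplus n}\simeq\bar R\otimes_RA$ as $\bar R$-modules, where $\bar R$ acts on the first tensor factor. So $A$ is faithfully flat over $\bar R$. In particular $\bar R\to A$ is injective on every fiber, and $A/\bar R$ is flat over $R$. By Lemma \ref{lem:forget} the map is bijective on the fiber at $\sigma_0$, hence on completions there.

The algebra $A$ acts faithfully on the module $M$ of Corollary \ref{cor:M}, since it is torsion free and acts faithfully at the generic point. By Lemma \ref{lem:rep}, $\Frac R$ is algebraically closed in $\Frac R_1$, and $\bar R$ is generically \'etale over $R$. So $\bar R\otimes_R\Frac R_1$ is a product of fields with the same idempotents as $\bar R\otimes_R\Frac R$. It follows that the $b_i$ are linearly independent over $R_1$ in $\End_{R_1}(M)$.

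Let $\widehat R\subset\widehat R_1$ be the completions at $\sigma_0$ and at a smooth point above it. Any $a\in A$ acts on $M\otimes_{R_1}\widehat R_1$ as $\sum c_ib_i$, with $c_i\in\widehat R$. Both $a$ and the $b_i$ are matrices over $R_1$, so linear independence gives $c_i\in\Frac R_1$. The $c_i$ are killed by all $R$-linear derivations. They are therefore algebraic over $\Frac R$, and so lie in $\Frac R$. By faithfulness, $A/\bar R$ is torsion. Being flat, it is zero.

It remains to deduce that $\cO_\cL\to\LL\Wh$ is an isomorphism. It suffices to check, for each $E\in\QCoh(\cB)$, that
\[
(r^*\pi_*E)^\fr\longrightarrow\mu^\fr(E\star\Wh)
\]
is an isomorphism. If $E$ is pulled back from $\cG$, this follows from $\bar R=A$. If $\pi_*E=0$, both sides vanish by \eqref{eq:xi}. These two classes generate $\QCoh(\cB)$, as the second is the right orthogonal of the first.
\end{proof}

\section{Compact objects}\label{sec:compact}

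We now know that $\LL$ is the quotient by irregular sheaves. It has a fully faithful right adjoint $\LL^R$, and the image of $\WW$ is the left orthogonal of the irregular sheaves. The category $\cA$ is compactly generated by the objects $F_\xi$ corepresenting the microstalks $\mu_\xi$ at smooth points of $\cN$. We begin with their behavior along the Harder--Narasimhan strata. Fix $s\in S$.

\begin{lemma}\label{lem:HN}
There are quasi-compact opens $U_0\subset U_1\subset\cdots$ exhausting $\Bun$, with the following properties.
\begin{enumerate}
\item Extension by zero from $U_i$ preserves nilpotence. In particular, compact objects of $\cA$ are extended by zero from some $U_i$.
\item Let $Q_i$ be restriction to $U_i\setminus U_{i-1}$ followed by extension by zero, where $U_{-1}=\emptyset$. Then $Q_i\simeq\nabla_{-\gamma}\circ Q_{i'}\circ\nabla_\gamma$, for some coweight $\gamma$ at $s$ and some $i'$ in a fixed finite set.
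\end{enumerate}
\end{lemma}

\begin{proof}
For $c\gg0$, we use the stratification of $\Bun_G(C)$ from \cite[\S7 and Appendix B]{DG}. Its strata are indexed by a discrete set of dominant rational coweights $\nu$. If $\nu$ defines the parabolic $P$ with Levi $L$, the stratum consists of the $P$-bundles whose $L$-bundle has Harder--Narasimhan type $\le c\rho+\nu$ in the order for $L$. All slopes of the nilradical are then at least $c$. Let $U_0$ be the preimage of the stratum $\nu=0$. Refine the other strata by the relative positions with $P$ of the flags at $S$, and enumerate the pieces so that the partial unions $U_i$ are open.

(1) Let $\cS=U_i\setminus U_{i-1}$. By the slope bound, $\cS$ is a unipotent gerbe over an open $\cM\subset\Bun_L(C,S)$. Let $\cS^-\to\cM$ be the analogous stack for the opposite parabolic. Again by the slope bound, $\cS^-\to U_i$ is smooth and $\cS^-\to\cM$ is a bundle of affine spaces. A central cocharacter of $L$ contracts it onto the zero section, which is the preimage of $\cS$.

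A nilpotent sheaf $F$ on $U_{i-1}$ is monodromic, so it pulls back to a conic sheaf on the complement of the zero section. Its extension by zero is a proper pushforward from the weighted real blow-up, where it is an external product with $k_{(0,\infty)}$. Let $\xi$ be a covector over the zero section in the microsupport of the extension, and let $\zeta$ be its restriction to $\cM$. By the estimate for proper pushforward, the pullback of $\zeta$ to $\cS^-$ meets $ss(F)$. So $\zeta$ is the Levi part of a nilpotent Higgs field, and is nilpotent. By the slope bound, $\xi$ takes values in the Lie algebra of $P$, with Levi part $\zeta$. Hence $\xi$ is nilpotent.

(2) Let $\gamma'$ be a dominant central coweight of $L$. Twisting by $\gamma'$ at $s$ gives a bundle of affine spaces $\cS\to\cS'$, where $\cS'$ has index $\nu+\gamma'$. This bundle is the restriction to $\cS'$ of the Hecke correspondence of relative position $\gamma$, for a Weyl translate $\gamma$ of $\pm\gamma'$. Indeed, that Schubert cell is a single orbit of the part of the Iwahori subgroup lying in the loop group of the unipotent radical of $P$. All sheaves on $\cS$ are pulled back from $\cS'$. So base change gives $Q_\cS\simeq\Delta_\gamma\circ Q_{\cS'}\circ\Delta_{-\gamma}$, with no shift. Finitely many $\nu$ give all the others by such translations.
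\end{proof}

Call a functor \emph{left bounded} if it is left $t$-exact up to a shift. On quasi-coherent sheaves we use the standard $t$-structure.

\begin{lemma}\label{lem:bounds}
\leavevmode
\begin{enumerate}
\item For a quasi-compact open $j:U\to\Bun$, the functors $H_Vj_!$ are left bounded, uniformly in $V$.
\item The functor $\LL$ has bounded amplitude, and $\LL^R$ is left bounded.
\item The functors $\LL Q_i\LL^R$ are left bounded, uniformly in $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Adding level structure, write $U$ as the quotient of a variety $U'$ by a connected group, and let $q:U'\to\Bun$ be the projection. A bounded Hecke correspondence is affine over $\Bun\times\Bun$. By Artin vanishing, $H_Vq_!$ is left bounded in terms of the size of an affine cover of $U'$. For $F$ bounded below on $U$, the sheaf $H_Vq_!q^*F$ is filtered by shifts of $H_Vj_!F$, indexed by the compactly supported cohomology of the group. Over any quasi-compact open, the lowest perverse cohomology of the lowest term survives. This gives the bound.

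(2) The structure sheaf of the diagonal of a flag variety is a retract of a finite complex of external products of line bundles. So the amplitude of $E\in\QCoh(\cL)$ is controlled by that of $\pi_*E(\lambda)$, for finitely many $\lambda$. For $E=\LL F$ these are given by $\mu^\fr(\cO(\lambda)\star F)$, and $\mu^\fr$ is $t$-exact. The claim for $\LL^R$ follows by adjunction.

(3) Each $\nabla_y$ is an autoequivalence preserving irregular sheaves. So it induces an autoequivalence of $\QCoh(\cL)$, compatibly with $\LL$ and $\LL^R$. By (2), this autoequivalence and its inverse are left bounded. Every $\nabla_\gamma$ is conjugate to a line bundle under one of the finitely many $\nabla_u^{\pm1}$ with $u\in W$. So the $\nabla_\gamma$ are uniformly left bounded on $\QCoh(\cL)$. Each single $\LL Q_{i'}\LL^R$ is left bounded by (1) and (2). Now apply Lemma \ref{lem:HN}(2).
\end{proof}

\begin{proposition}\label{prop:compact}
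The functor $\LL$ embeds the compact objects of $\cA$ fully faithfully in $\Coh(\cL)$.
\end{proposition}

\begin{proof}
The Steinberg stack at $s$ has a regular embedding $\iota$ into the smooth stack $\dB/\dB\times_{B\dG}\dB/\dB$, with normal bundle $\check{\mathfrak g}$. Let $\mathbf 1\in\cH_s$ be the unit, and let $K$ be the cone of $\iota^*\iota_*\mathbf 1\to\mathbf 1$. It is a finite extension of objects $Z_V[d]$ with $d\geq2$. The complex $\iota^*\iota_*\mathbf 1$ is perfect, so it is built from the objects $\cO(\lambda)\star\Xi_s\star\cO(\lambda')$. By Proposition \ref{prop:kernel}, both it and its adjoint kill irregular sheaves. Hence $F\to K^{\star m}\star F$ is an isomorphism for irregular $F$, and in general its fiber lies in the image of $\WW$.

For full faithfulness we must show that $\Hom(F',F)=0$ when $F'$ is irregular and $F$ is compact. By Lemma \ref{lem:HN}, $F=j_!F_U$ for a quasi-compact $U$. Write $F'$ as the colimit of its truncations, and $F$ as the limit of the $j_!\tau^{\ge -i}F_U$. We may thus assume that $F'$ is bounded above and $F_U$ is bounded below. Now $\Hom(F',F)=\Hom(K^{\star m}\star F',F)$ is an extension of complexes $\Hom(F',H_VF)[-d]$ with $d\geq2m$. By Lemma \ref{lem:bounds}(1), it lies in degrees at least $2m$ minus a constant. As $m$ is arbitrary, it vanishes.

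Next we show that $\LL F$ is bounded. Let $\mathbb D$ be Verdier duality. It commutes with microstalks and Hecke functors, so
\[
\mu(H_VF_\xi)^*=\Hom(H_{V^*}\Wh,\mathbb DF_\xi)=\Hom(F_\xi,\mathbb DH_{V^*}\Wh)=\mu_\xi(H_{V^*}\Wh)^*.
\]
This is discrete by Corollary \ref{cor:perverse} and Proposition \ref{prop:flat}. Hence $\mu^\fr$ takes compact objects to bounded complexes. Applying this to the objects $\cO(\lambda)\star F$ shows that $\LL F$ is bounded.

Finally, the fiber of $F\to K^{\star m}\star F$ is compact and lies in the image of $\WW$, so $\LL$ takes it to a perfect complex. The complex $\LL(K^{\star m}\star F)$ lies in degrees at most a constant minus $2m$. Thus $\LL F$ has coherent cohomology.
\end{proof}

\begin{proposition}\label{prop:surj}
Every $E\in\Coh(\cL)$ is the image under $\LL$ of a compact object.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:compact}, it suffices to exhibit $E$ as a retract of such an image. We use that $\Hom(E,-)$ commutes with filtered colimits which are uniformly bounded below.

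Let $j_i:U_i\to\Bun$ be the inclusions. Then $E=\colim_i\LL j_{i!}j_i^*\LL^RE$. Each term is filtered by objects $\LL Q_{i'}\LL^RE$, so by Lemma \ref{lem:bounds}(3) the terms are uniformly bounded below. Hence $E$ is a retract of $\LL j_{i!}F$, for some $F\in\Sh_\cN(U_i)$ which is bounded below. The same argument applied to the truncations of $F$ lets us assume that $F$ is bounded.

The semisimple part of an automorphism of a bundle has constant conjugacy class along $C$. Since $S\ne\emptyset$, all stabilizers of $U_i$ are therefore unipotent, and so contractible. Stratifying $U_i$ by gerbes, we see that Ext groups between perverse objects of $\Sh_\cN(U_i)$ vanish above a fixed degree. The corepresentatives of microstalks, one for each of the finitely many components of $\cN$ over $U_i$, are compact projective generators of this category. So $F$ is a retract of a finite complex of direct sums of these generators.

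Such a complex is a filtered colimit of complexes of finite sums, placed in the same range of degrees. Their extensions by zero are compact, and their images under $\LL$ are uniformly bounded below by Proposition \ref{prop:compact}. So $E$ is a retract of one of these images.
\end{proof}

\end{document}
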